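\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\D}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
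\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Geodesics of $\sqrt{8/3}$-Liouville quantum gravity wind with variance $4\pi^2-36$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \textit{Liouville quantum gravity (LQG)} surface carries both a distance function and a conformal structure.
For $\gamma=\sqrt{8/3}$ the distance function is that of a Brownian surface, and its geodesics are well understood as curves in a metric space.
Much less is known about them as curves in the plane.
We compute exactly how they spiral.
Let $P$ be a geodesic started from a typical point and parameterized by length.
In any conformal chart, the angle through which $P$ turns around its starting point between times $t$ and $1$ is asymptotically Gaussian as $t\to0$, with variance $(4\pi^2-36)\log t^{-1}$.
Equivalently, $P$ winds around its endpoint at the same rate as an $\mathrm{SLE}_\kappa$ curve with $\kappa=\frac23(\pi^2-9)\approx0.58$.
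The proof uses the fact that conformal moduli depend holomorphically on the twists with which the pieces of a surface are glued.
This allows us to replace Brownian disks and metric balls by flat cylinders inside suitable expectations.
\end{abstract}

\tableofcontents

\section{Introduction}
Fix $\gamma\in(0,2)$ and let $h$ be a variant of the Gaussian free field (GFF) on a planar domain.
\textit{Liouville quantum gravity} (LQG) is the random geometry described formally by the metric tensor $e^{\gamma h}|\D z|^2$.
It is made rigorous through an area measure $\mu_h$ \cite{DS11} and a distance function $D_h$ \cite{DDDF20,GM21}.
Adding a constant $c$ to $h$ multiplies distances by $e^{\xi c}$, where $\xi=\gamma/d_\gamma$ and $d_\gamma$ is the Hausdorff dimension of $D_h$.
See \cite{BP,DDG} for background.

Put $Q=2/\gamma+\gamma/2$.
A conformal map $\phi$ carries $\mu_h$ and $D_h$ to the measure and metric of the field $h\circ\phi^{-1}+Q\log|(\phi^{-1})'|$.
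Almost surely this is true for every $\phi$ at once, by Sheffield and Wang \cite{SW16} for the measure and by Devlin \cite{Dev26} for the metric.
An LQG surface is therefore a single object with a metric and a conformal structure, and one can ask how the first lies inside the second.

The most natural place to ask is \textit{pure gravity}, where
\[
  \gamma=\frac4{\sqrt6},\qquad Q=\frac5{\sqrt6},\qquad d_\gamma=4,\qquad \xi=\frac1{\sqrt6}.
\]
Here LQG surfaces are isometric to Brownian surfaces \cite{MS-II,GM21}, and each structure is exactly solvable by itself: the metric through the Brownian snake, and the conformal structure through the GFF.
The metric determines the conformal structure \cite{MS-III,GMS20}, but in a way which is too indirect to yield formulas.

\subsection{Geodesics of LQG metrics}
Describing LQG geodesics as planar curves is one of the main open problems about the LQG metric; see \cite[Section 7]{GM21} and \cite{DDG}.
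The existing results are qualitative or give bounds.
Geodesics from a typical point merge \cite{GM20,GPS22}.
They are not locally absolutely continuous with respect to any Schramm--Loewner evolution (SLE) \cite{MQ20}.
Their Euclidean dimension is deterministic \cite{GPS22} and larger than one \cite{FG}, and further zero-one laws along geodesics are proved in \cite{BK26}.
The Euclidean dimension of a metric ball boundary is known in terms of $d_\gamma$ \cite{GPS22}, and so is the law of the conformal modulus of a Brownian annulus \cite{ARS}.
We know of no such exact result in the literature for the Euclidean shape of a geodesic, for any $\gamma$.

A basic characteristic of a random planar curve is its \textit{winding} around an endpoint.
For $\mathrm{SLE}_\kappa$, the winding accumulated before coming within distance $\epsilon$ of an interior endpoint is asymptotically Gaussian with variance $\kappa\log\epsilon^{-1}$ \cite{Sch00}.
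Thus the winding determines $\kappa$.
Its asymptotics do not change under conformal maps, so they are a property of a quantum surface and not of a chart.

\subsection{Outline of main results}
From now on $\gamma=\sqrt{8/3}$.
Let $(\CC,h,0,\infty)$ be the $\gamma$-quantum cone \cite{DMS21}, which describes an LQG surface near a typical point.
As a metric measure space it is the Brownian plane \cite{CL14,MS-II}.
There is a unique geodesic ray $P\colon[0,\infty)\to\CC$ from $0$, parameterized by $D_h$-length.
Let $\log P(t)$, $t>0$, be a continuous branch of its logarithm.

\begin{thm}\label{thm:main}
As $n\to\infty$, in law with respect to local uniform convergence,
\[
  \left(\frac{\log P(e^{-ns})-\log P(1)+6ns}{\sqrt n}\right)_{s\ge0}
  \ \longrightarrow\ \left(6W^1_s+\i\sqrt{4\pi^2-36}\;W^2_s\right)_{s\ge0},
\]
where $W^1$ and $W^2$ are independent standard Brownian motions.
\end{thm}

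The real part is easy to read off from circle averages of the field.
The content of the theorem is the imaginary part.

\begin{cor}\label{cor:main}
Let $h'$ be a random distribution whose restriction to some neighborhood of $0$ is absolutely continuous with respect to a whole-plane GFF minus $\gamma\log|\cdot|$.
This is the situation at a point sampled from the area measure of a $\sqrt{8/3}$-LQG surface.
Let $P'$ be any $D_{h'}$-geodesic from $0$, and let $\Theta_\epsilon$ be the change in $\arg P'$ after $P'$ first hits $\{|z|=\epsilon\}$.
Then as $\epsilon\to0$, in law,
\[
  \frac{\Theta_\epsilon}{\sqrt{\log\epsilon^{-1}}}\ \longrightarrow\ \mathcal N\left(0,\ \tfrac23(\pi^2-9)\right).
\]
The same holds in any conformal chart centered at $0$, even one which depends on $h'$.
\end{cor}

Our argument relies on the spatial Markov property of Brownian surfaces, so it does not apply to other values of $\gamma$.
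It also does not determine the Euclidean dimension of geodesics.

Here is how the proof goes.
We explore the Brownian plane along the level sets of the distance from $\infty$.
Up to a stationary error, $\log P(t)-6\log t$ is a complex martingale $M_t$, which jumps whenever a bubble is attached to the explored region.
The variance of $\re M$ is known.
So it is enough to compute $\E[(M_e-M_1)^2]$, with no absolute value, since this is the difference between the variances of the real and imaginary parts.

The advantage of this quantity is that it is built from holomorphic functions.
Cut the surface along a curve, rotate one side, and glue it back.
Conformal moduli are boundary values of holomorphic functions of this twist, and an imaginary twist amounts to inserting a flat cylinder.
In a Brownian surface many twists are uniformly distributed.
By the mean value property, averaging over such a twist has the same effect as replacing the twisted piece by a half-infinite flat cylinder.
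We prove this in Section \ref{sec:twist}.

The geodesic is \textit{not} a holomorphic function of the twists, and this produces a correction term.
To evaluate it we also grow a metric ball from $0$ until it touches the boundary of the explored region.
This cuts the plane into four pieces, each of which can be flattened.
What remains is an explicit integral over flat spheres with four ends, computed in Section \ref{sec:flat}.
The martingale is analyzed in Section \ref{sec:mart}, and Section \ref{sec:proof} concludes.

Several of the ingredients have classical sources.
Holomorphic dependence on a twist underlies Arnold's complex rotation numbers \cite{BG15}, and averaging over a rotation by the mean value property is a device of Herman \cite{Her83} and Avila and Bochi \cite{AB02}.
The flat surfaces are those of Strebel \cite{Str84}, and we uniformize them as Mandelstam \cite{Man73} does.
The martingale approximation is Gordin's \cite{Gor69}.

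\section{Preliminaries}
\subsection{Notation}
Write $D=D_h$, $\mu=\mu_h$, and $\DD$ for the unit disk.
Constants $c,C>0$ may change from line to line.
Rescaling a Brownian surface means multiplying distances, boundary lengths and areas by $\lambda$, $\lambda^2$ and $\lambda^4$.
All surfaces are oriented.
A law on surfaces with a root on the boundary is \textit{invariant under re-rooting} if it is unchanged when the root is moved by a fixed fraction of the boundary length.
We write $\FF$ for the law of the free Brownian disk with perimeter $1$ and a uniform root, and $\FF^\bullet$ for the law of the free pointed Brownian disk with perimeter $1$.
For $x>0$ put
\begin{equation}\label{eq:pg}
  p=\frac{x}{1+x},\qquad g(x)=(1+x)\log(1+x)-x\log x .
\end{equation}

\subsection{Horoballs in the Brownian plane}
Let $b(z)=\lim_{t\to\infty}(t-D(z,P(t)))$, so that $b(P(t))=t$.
For $t>0$, let $U_t$ be the connected component of $\{b<t\}$ containing $0$, and let $O_t$ be the complement in the Riemann sphere of $\bigcap_{s>t}\overline{U_s}$.
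Both are simply connected, and both are rooted at $P(t)$.
Their boundaries carry natural length measures, with total masses $Z_{t-}$ and $Z_t$ respectively.

If $Z$ does not jump at $t$, then $\partial U_t=\partial O_t$.
At a jump time, $\partial O_t$ is a figure eight which bounds $U_t$ and a \textit{bubble} $B_t$.
We then define $x_t>0$ and $\theta_t\in(0,2\pi)$ as follows: the bubble has perimeter $x_tZ_{t-}$, and it touches $\partial U_t$ at counterclockwise length $\frac{\theta_t}{2\pi}Z_{t-}$ from $P(t)$.
The bubble is rooted at this pinch point.
Let $(\cF_t)$ be the usual filtration generated by the part of the Brownian snake which encodes the complement of $O_t$.
The following collects what we need from the theory of Brownian surfaces.

\begin{prop}\label{prop:input}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{in:scale} The Brownian plane is invariant under reflection, and invariant and ergodic under rescaling.
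The process $Z$ is the continuous-state branching process with mechanism $\sqrt{8/3}\,\lambda^{3/2}$, started from $0$ and conditioned to survive.
In particular $\E[e^{-\lambda Z_t}]=(1+t\sqrt{2\lambda/3})^{-3}$.
The diameter of $U_1$ has a polynomial tail.
\item\label{in:markov} For every stopping time $T\in(0,\infty)$, the rooted surface $O_T$, rescaled to have perimeter $1$, is independent of $\cF_T$.
Its law $\OO$ does not depend on $T$ and is invariant under re-rooting and reflection.
\item\label{in:poisson} In the clock $\tau=\int_1^tZ_s^{-1/2}\D s$, the marks $(x_t,\theta_t,B_t)$ for $t>1$, with $B_t$ rescaled to have perimeter $1$, form a Poisson point process independent of $\cF_1$ with intensity
\[
  \sqrt{\tfrac3{2\pi}}\ \D\tau\ (1+x)x^{-5/2}\D x\ \frac{\D\theta}{2\pi}\ \FF(\D B).
\]
Together with $\cF_1$, the marks (with each bubble recorded through its snake) generate the filtration.
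\item\label{in:disk} If the law of the Brownian plane is weighted by $\sqrt{2\pi/3}\,Z_1^{-1/2}$, then $U_1$, pointed at $0$ and rescaled to have perimeter $1$, has law $\FF^\bullet$.
\item\label{in:touch} Let $U$ have law $\FF^\bullet$.
Let $K$ be the interior of the filled metric ball around the marked point, grown until it touches $\partial U$, and let $V=U\setminus\overline K$.
Root both at the unique touching point.
The perimeter $a$ of $K$ has density $\frac32(1+a)^{-5/2}$.
Given $a$, the surfaces $K$ and $V$ are independent and invariant under re-rooting, and $V$ is a free Brownian disk whose boundary consists of $\partial K$ and $\partial U$, with total length $1+a$.
\end{enumerate}
\end{prop}

These facts are often stated for the snake or for the Brownian sphere with two marked points, whose law on $\cF_t$ becomes that of the plane after weighting by $Z_t$.
For \ref{in:scale} and \ref{in:disk} see \cite{CL14,LGR21}.
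Item \ref{in:markov} is the special Markov property of the snake: $O_T$ is encoded by a Poisson collection of trajectories indexed by its boundary, together with one infinite trajectory at a uniform position.
In \ref{in:poisson}, the bubbles are the excursions of the snake above its running minimum \cite{AL18}, and these are free Brownian disks \cite{LG19}.
Their uniform attachment is part of the description of the L\'evy net in \cite{MS-ax}.
The sizes and attachment points determine the net \cite[Section 3]{MS-ax}, hence the order in which the snake visits the bubbles.
Since the net has no volume, the snake is recovered by concatenation.
The decomposition \ref{in:touch} is from \cite{LGR23}.
The hull $K$ is again encoded by a Poisson collection indexed by its boundary, which gives its invariance under re-rooting.

We also use two facts about conformal structures.
First, the conformal structure of an open subset of a Brownian surface is a measurable function of its orientation, internal metric and area measure.
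Indeed, Brownian motion is the limit of random walks on Poisson--Voronoi tessellations \cite{GMS20}, and these walks are defined locally; see \cite[Section 12]{HWWM} for details.
Second, a Brownian disk with its conformal structure, area and boundary length is a quantum disk with its LQG area and length measures, up to deterministic constants \cite{MS-II,MS-III}.

\subsection{Euclidean estimates}
We take the quantum cone in its circle average embedding and put $X_s=h_{e^s}(0)+Qs$.
Then $X_{-s}=W_s-(Q-\gamma)s$ for $s\ge0$, where $W$ is a standard Brownian motion, and $(X_s)_{s\geq0}$ is a Brownian motion with drift $Q-\gamma$ conditioned to stay positive.
The non-radial part of $h$ is that of an independent whole-plane GFF \cite{DMS21}.
Note that $\xi(Q-\gamma)=1/6$.

For $k\in\ZZ$ let $A_k=\{e^k\le|z|\le e^{k+1}\}$ and $A_k^+=A_{k-1}\cup A_k\cup A_{k+1}$.
Let $d_k^+$ be the $D$-diameter of $A_k$, and let $d_k^-=\inf\{D(z,w):z\in A_k^+,\ |z-w|\ge e^{k-2}\}$.
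By Weyl scaling and \cite[Propositions 3.1 and 3.9]{DFGPS}, uniformly in $k$,
\begin{equation}\label{eq:moments}
  e^{-\xi X_k}d_k^+\text{ has bounded moments of each order less than }6,\quad
  e^{\xi X_k}/d_k^-\text{ has bounded moments of all orders.}
\end{equation}

\begin{lemma}\label{lem:radial}
For each $\epsilon>0$ there is a random variable $R$ with an exponential tail such that
\begin{equation}\label{eq:holder}
  \left|\log D(0,z)-\tfrac16\log|z|\right|\le\epsilon\,|\log|z||+R\qquad\forall z\neq0 .
\end{equation}
Moreover, $n^{-1/2}(\log|P(e^{-n})|+6n)\to\mathcal N(0,36)$ in law as $n\to\infty$.
\end{lemma}
\begin{proof}
If $z\in A_k$, then $d_k^-\le D(0,z)\le\sum_{j\le k}d_j^+$.
The bound \eqref{eq:holder} follows from \eqref{eq:moments}, Gaussian tail bounds for $X$, and a union bound over $k$.
The same inequalities and Borel--Cantelli give $\log D(0,z)=\xi X_k+O(\log|k|)$ for $z\in A_k$, almost surely as $k\to-\infty$.
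If $P(e^{-n})\in A_k$, it follows that $k+6n=-\sqrt6\,W_{|k|}+O(\log n)$ and $|k|\sim6n$.
\end{proof}

Extend the logarithm to $\CC\setminus P$ by continuing $\log P(t)$ from the left side of $P$.

\begin{lemma}\label{lem:osc}
Let $\rho\ge1$ be a random variable such that $\log\rho$ has finite moments of all orders.
Then the oscillation of $\log z$ over $\{1\le D(0,z)\le\rho\}$ is in $L^2$.
\end{lemma}
\begin{proof}
We first show that the oscillation over $A_k$ is at most $C(1+d_k^+/d_k^-)$.
Every point of $A_k$ is joined to $P$ by a circular arc which does not cross $P$, so it is enough to consider points of $P\cap A_k$.
The part of $P$ between its first and last visits to $A_k$ has length at most $d_k^+$.
Cut it into steps as follows.
From a point of $A_k^+$, run until the Euclidean displacement reaches $e^{k-2}$, and then, if necessary, until $P$ is back in $A_k^+$.
There are at most $1+d_k^+/d_k^-$ steps.
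The first part of a step changes the argument by at most $1$.
An excursion away from $A_k^+$ is a simple arc with both ends on one circle around $0$, lying on one side of that circle, so it changes the argument by at most $2\pi$.
This proves the claim.

By \eqref{eq:moments}, the ratios $d_k^+/d_k^-$ are bounded in $L^3$.
By \eqref{eq:holder}, the set in the lemma lies in $\bigcup_{|k|\le N}A_k$, where $N$ has all moments.
Sum over $k$ and apply H\"older's inequality.
\end{proof}

\section{Averaging over twists}\label{sec:twist}
The goal of this section is to show that a uniformly twisted piece of a surface can be replaced by a flat cylinder.
We first set up the objects involved.

\begin{defn}
A \textnormal{cap} is an increasing homeomorphism $\chi$ of $\RR$ such that $\chi(u)-u$ is $2\pi$-periodic with mean zero.
We think of it as the disk $\DD$ with its boundary parameterized by $u\mapsto e^{\i\chi(u)}$ and rooted at $u=0$.
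The cap \textnormal{re-rooted by} $\vartheta$ is $\chi^\vartheta(u)=\chi(u+\vartheta)-\vartheta$.
The \textnormal{flat cap} is $\chi(u)=u$; it is conformally a half-infinite flat cylinder.
\end{defn}

A \textit{configuration} is a finite connected graph $\bG$ with edge lengths, embedded in $\CC\setminus\{0\}$ so that $0$ and $\infty$ lie in distinct faces $F_0$ and $F_\infty$.
Each other face has a marked interior point.
Each face has a root corner, and the roots of $F_0$ and $F_\infty$ are at the same point of $\bG$.
Let $\eta_i$ be the boundary of the face $F_i$, traced counterclockwise from its root in time $2\pi$, at constant speed for the edge lengths.
There are a unique cap $\chi_i$ and a unique conformal map $\phi_i\colon\DD\to F_i$, taking $0$ to the marked point, such that $\eta_i=\phi_i(e^{\i\chi_i})$.
For $F_\infty$ we use the exterior of $\DD$ instead, with $\phi_\infty(\infty)=\infty$.
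For $i\in\{0,\infty\}$ put
\begin{equation}\label{eq:Lambda}
  \Lambda(F_i)=\frac1{2\pi}\int_0^{2\pi}\big(\log\eta_i(u)-\i\chi_i(u)\big)\,\D\chi_i(u),
  \qquad \Phi=\Lambda(F_\infty)-\Lambda(F_0),
\end{equation}
where the two branches of the logarithm agree at the root.

Thus $\Lambda(F_i)$ is a logarithm of the derivative of $\phi_i$ at its marked point.
We call $\Phi$ the \textit{multiplier} of the configuration.
Since $F_0$ and $F_\infty$ are disjoint, Gr\"otzsch's inequality gives $\re\Phi\ge0$.
If the root of $F_i$ is moved by $\vartheta$ along its boundary, and the logarithm is continued along the way, then
\begin{equation}\label{eq:reroot}
  \Lambda(F_i)\ \text{ changes to }\ \Lambda(F_i)+\i\vartheta .
\end{equation}
Gluing a flat cap into each face of $\bG$ gives a Riemann sphere $S(\bG)$, and hence a configuration.
We denote its multiplier by $m(\bG)$.
It depends only on $\bG$ as a rooted planar map with edge lengths, and this is all that we record when we treat $\bG$ as a random variable.

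\begin{defn}
A curve $\eta$ is \textnormal{regular} if there are $c,C>0$ such that $\sum_I(\diam\eta(I))^2\le C\delta^c$ for every $\delta>0$ and every family of disjoint intervals $I$ of length at most $\delta$.
A configuration is \textnormal{regular} if each edge, parameterized by length, is regular.
\end{defn}

Let $\cH^1$ be the Hardy space of integrable functions of angles $(\vartheta_i)$, one for each face, whose Fourier series involve only nonnegative powers of $e^{\i\vartheta_\infty}$ and of $e^{-\i\vartheta_i}$, $i\ne\infty$.

\begin{prop}\label{prop:twist}
Consider a random regular configuration with $\E|\Phi|<\infty$.
Assume that the law of $(\bG,(\chi_i))$ is unchanged when any one cap is re-rooted.
Then $\Phi$ is almost surely a measurable function of $(\bG,(\chi_i))$.
Almost surely, the function $\vartheta\mapsto\Phi(\bG,(\chi_i^{\vartheta_i}))$ belongs to $\cH^1$ and has mean
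\[
  m(\bG)+c(\chi_0,\chi_\infty),
\]
where $c$ is a measurable function which is invariant under re-rooting.
If $(\chi_0,\chi_\infty)$ has the same law, up to re-rooting, in two such random configurations, then the same function $c$ serves for both.
\end{prop}

Let us first check that the curves we care about are regular.

\begin{lemma}\label{lem:regular}
Let $F$ be a random bounded open subset of the quantum cone whose law, as a metric measure space and up to rescaling, is absolutely continuous with respect to that of a free Brownian disk.
Then almost surely its boundary, parameterized by boundary length, is regular.
\end{lemma}
\begin{proof}
The idea is that $F$ is a H\"older domain, so that we can estimate shadows of Whitney squares as in \cite{JS00}.
Let $\phi\colon\DD\to F$ be conformal.
The area and boundary length of $F$ pull back to those of a quantum disk.
Standard moment bounds for these measures and for $\mu$ \cite{BP} give exponents $\beta_1,\beta_2,\beta_3>0$ and random constants with the following properties.
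The set $\{|w|>1-\delta\}$ has mass at most $C\delta^{\beta_1}$.
An arc of $\partial\DD$ with boundary length at most $\delta$ has Euclidean length at most $C\delta^{\beta_2}$.
A Euclidean disk of radius $r$ contained in $F$ has $\mu$-mass at least $cr^{\beta_3}$.

By Koebe's theorem, the first and third properties give $(1-|w|)|\phi'(w)|\le C(1-|w|)^{\beta_1/\beta_3}$.
So $\phi$ is H\"older continuous, and therefore $\partial F$ has upper Minkowski dimension less than $2$ \cite{SS91}.
It follows that $\phi(\{|w|>1-2^{-n}\})$ has area at most $C2^{-cn}$.

For a dyadic arc $J\subset\partial\DD$, let $e_J$ be the diameter of the image of its Whitney square.
By Koebe's theorem, the sum of $e_J^2$ over arcs of generation $n$ is at most $C2^{-cn}$.
If $J$ has generation $n$, then $\diam\phi(J)\le C\sum_{k\ge n}\max e_{J'}$, where the maximum is over subarcs $J'$ of generation $k$.
By Minkowski's inequality, the sum of $(\diam\phi(J))^2$ over generation $n$ is also at most $C2^{-cn}$.
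In a family of disjoint arcs, each is covered by two dyadic arcs of comparable length, and each dyadic arc is used boundedly many times.
The lemma now follows from the second property.
\end{proof}

For a cap $\chi$, let $\chi_\delta$ be its convolution with a Gaussian kernel of width $\delta$.
This is a real analytic cap, and the operation commutes with re-rooting.
The next lemma uses nothing about a face except the regularity of its boundary.
This matters because we will apply it to metric balls.

\begin{lemma}\label{lem:half}
Let $\phi$ map $\DD$ conformally onto a bounded domain and be continuous on $\overline\DD$.
Suppose that $\eta=\phi(e^{\i\chi})$ is regular.
Then $\eta\in H^{1/2}$, and $\phi(re^{\i\chi_\delta})\to\eta$ uniformly and in $H^{1/2}$ as $\delta\to0$ and then $r\to1$.
\end{lemma}
\begin{proof}
The squared $H^{1/2}$ seminorm of a function $f$ on the circle is at most $C\sum_n\sum_I(\diam f(I))^2$, where $I$ runs over dyadic intervals of generation $n$.
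Fix $n$ and $r\in[1/2,1)$, and write $J=e^{\i\chi(I)}$.
Beurling's estimate says that the harmonic measure of $\phi(J)$ seen from $z$ is at most $C(\diam\phi(J)/\dist(z,\phi(J)))^{1/2}$.

If $|J|\ge1-r$, then every point of $rJ$ sees $J$ with harmonic measure at least $c$.
Hence $\diam\phi(rJ)\le C\diam\phi(J)$.
If $|J|<1-r$, put $\rho_J=|J|/(1-r)$ and $e_J=(1-r)|\phi'(rw)|$ for some $w\in J$.
The estimates of Koebe and Beurling give
\[
  \diam\phi(rJ)\le C\rho_Je_J,\qquad \rho_J^2e_J\le C\diam\phi(J),\qquad \sum_J\rho_Je_J^2\le C\,\mathrm{area}(\phi(\DD)).
\]
By H\"older's inequality, $\sum\rho_J^2e_J^2\le(\sum\rho_Je_J^2)^{2/3}(\sum\rho_J^4e_J^2)^{1/3}$.
Combining the two cases, $\sum_I(\diam\phi(rJ))^2\le C2^{-cn}$, uniformly in $r$.
Dominated convergence gives $\phi(re^{\i\chi})\to\eta$ in $H^{1/2}$.

Taking $r=1/2$ shows that $\chi(u)-u$ is in $H^{1/2}$.
Thus $\chi_\delta-\chi\to0$ uniformly and in $H^{1/2}$, and this convergence survives composition with the smooth function $\phi(re^{\i\,\cdot})$.
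\end{proof}

Fix $y,\delta>0$.
In each flat cap of $S(\bG)$, keep only the collar of height $y$ next to the graph, and glue the analytic cap $\chi_{i,\delta}$ to the far side of the collar.
We align the root of the cap with the root corner along a straight segment across the collar.
Let $S^{y,\delta}$ be the resulting sphere.
Define $\Phi^{y,\delta}$ by \eqref{eq:Lambda} for the two caps containing $0$ and $\infty$, continuing the logarithm along these segments.

\begin{lemma}\label{lem:approx}
For a regular configuration, $\lim_{y\to0}\limsup_{\delta\to0}|\Phi^{y,\delta}-\Phi|=0$.
\end{lemma}
\begin{proof}
The idea is to map $S^{y,\delta}$ to the original sphere by a function which is holomorphic except on the collars, where it has little energy.
Fix $r<1$.
Define $\psi$ to be $\phi_i(r\,\cdot)$ on the cap $i\ne\infty$, and $\phi_\infty(r^{-1}\cdot)$ on the cap $\infty$.
On $\bG$, let $\psi$ be the given embedding.
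Extend it harmonically to each collar.

A harmonic function on a cylinder of height $y$ which equals $\eta_i$ on both ends has energy
\[
  4\pi\sum_k|k|\tanh(|k|y/2)\,|\hat\eta_i(k)|^2 .
\]
This tends to $0$ with $y$, because $\eta_i\in H^{1/2}$.
Apply Lemma \ref{lem:half} to each face, using $1/\phi_\infty(1/\cdot)$ for the unbounded one.
We find that as $\delta\to0$, then $r\to1$, then $y\to0$, the energy of $\psi$ on the collars tends to $0$, and on each collar $\psi$ becomes uniformly close to $\eta_i$.
In particular $\psi$ has one simple zero and one simple pole, at the marked points $0$ and $\infty$, and
\[
  \mathcal E\coloneqq\|\D\psi/\psi\|^2_{L^2(\text{collars})}\to0 .
\]

Let $z$ be a uniformizing coordinate on $S^{y,\delta}$ with the same zero and pole.
Then $L=\log(z/\psi)$ is a continuous function on the sphere with finite energy, and
\[
  L(\infty)-L(0)=\Phi^{y,\delta}-\Phi+2\log r .
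\]
The branches in this identity agree because $\psi$ is uniformly close to $\eta_i$ on the collars.
On a closed surface $\|\partial L\|_2=\|\bar\partial L\|_2$, and $\bar\partial L=-\bar\partial\psi/\psi$ vanishes off the collars.
So $\|\D L\|_2^2\le C\mathcal E$.
By Stokes' theorem,
\[
  2\pi|L(\infty)-L(0)|=\left|\int\D L\wedge\frac{\D\psi}{\psi}\right| .
\]
On the caps both forms are holomorphic, so their wedge product is zero.
The integral is therefore at most $C\mathcal E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
We first treat analytic caps.
Let $\zeta_i$ be the disk coordinate in the $i$th flat cap of $S(\bG)$, with $|\zeta_\infty|\ge1$ in the unbounded face.
For $0<|\lambda_i|<1$, remove $\{|\zeta_i|<|\lambda_i|\}$ and glue in $\chi_{i,\delta}$, sending its boundary point with parameter $u$ to $\zeta_i=\lambda_ie^{\i u}$.
In the unbounded face, use $\zeta_\infty=\lambda_\infty^{-1}e^{\i u}$ instead.
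Let $q(\lambda)$ be the ratio $\phi_\infty'(\infty)/\phi_0'(0)$ for the resulting sphere.

This is a standard plumbing family.
A small change of $\lambda_i$ is realized by a Beltrami coefficient in the flat collar which depends holomorphically on $\log\lambda_i$, so $q$ is holomorphic.
When $\lambda_i\to0$, the uniformizing maps converge, by Koebe compactness, to those of the two spheres into which the surface degenerates.
Hence $\lambda_0\lambda_\infty q(\lambda)$ extends to a holomorphic function on the polydisk without zeros.
Its logarithm at the origin is $m(\bG)+c_\delta(\chi_0)+c_\delta(\chi_\infty)$.
Here $c_\delta(\chi)$ is the multiplier of the sphere made from $\chi_\delta$ and a flat cap, which is invariant under re-rooting.

Take $\lambda_i=e^{-y-\i\vartheta_i}$ for $i\ne\infty$ and $\lambda_\infty=e^{-y+\i\vartheta_\infty}$.
By \eqref{eq:reroot} and continuity in $\vartheta$, we have $\Phi^{y,\delta}(\bG,(\chi_i^{\vartheta_i}))=2y+\log(\lambda_0\lambda_\infty q(\lambda))$.
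So this function of $\vartheta$ is continuous, lies in $\cH^1$, has nonnegative real part, and has mean
\begin{equation}\label{eq:center}
  m(\bG)+2y+c_\delta(\chi_0)+c_\delta(\chi_\infty).
\end{equation}

By Lemma \ref{lem:approx}, there are deterministic $y_n,\delta_n\to0$ such that $\Phi_n\coloneqq\Phi^{y_n,\delta_n}\to\Phi$ almost surely.
One sequence can be chosen to work for any two given laws.
This shows that $\Phi$ is a function of $(\bG,(\chi_i))$.
By invariance under re-rooting, almost surely $\Phi_n(\vartheta)\to\Phi(\vartheta)$ for almost every $\vartheta$, and $\Phi(\cdot)$ is integrable.

For $s>0$ the functions $e^{-s\Phi_n}$ belong to $\cH^1$ and are bounded by $1$, so the same is true of $e^{-s\Phi}$.
Since $|1-e^{-s\Phi}|\le s|\Phi|$, letting $s\to0$ gives $\Phi\in\cH^1$.
Write $\langle\cdot\rangle$ for the mean over $\vartheta$.
The mean value property gives
\[
  e^{-s\langle\Phi_n\rangle}=\langle e^{-s\Phi_n}\rangle\ \longrightarrow\ \langle e^{-s\Phi}\rangle=e^{-s\langle\Phi\rangle}\qquad\forall s>0 .
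\]
Hence $\langle\Phi_n\rangle\to\langle\Phi\rangle$.
By \eqref{eq:center}, the proposition holds with $c=\lim_n(c_{\delta_n}(\chi_0)+c_{\delta_n}(\chi_\infty))$.
\end{proof}

\section{Multipliers of flat surfaces}\label{sec:flat}
This section is deterministic.
We consider three graphs.
\begin{itemize}
\item $\bG_x$ is a figure eight with a loop of length $1$ around $0$ and a loop of length $x$ outside it.
Its root is the point of the first loop opposite to the vertex.
\item $\bG^a$ consists of a loop of length $a$ around $0$ inside a loop of length $1$.
The two loops touch at the root.
\item $\bG^a_{x,\theta}$ is obtained from $\bG^a$ by attaching a loop of length $x$ to the outside of the outer loop, at counterclockwise length $\theta/2\pi$ from the root.
\end{itemize}
Let $\E_a$ denote integration against $\frac32(1+a)^{-5/2}\D a$, and let $\E_x$ denote integration against $\frac1\pi x^{-1/2}(1+x)^{-1}\D x$.
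Both are probability measures on $(0,\infty)$.
With $p$ and $g$ as in \eqref{eq:pg}, define
\begin{equation}\label{eq:C}
  \mathsf C(x)=\E_a\left[\frac1{2\pi}\int_0^{2\pi}\i(\theta-\pi)\Big(m(\bG^a_{x,\theta})-m(\bG^a)-\i p(\theta-\pi)\Big)\,\D\theta\right].
\end{equation}
Our goal is the following evaluation.

\begin{prop}\label{prop:flat}
We have $m(\bG_x)=p\,g(x)$, and
\begin{equation}\label{eq:integral}
  \int_0^\infty\left[\big(p\,g(x)-3\log(1+x)\big)^2-\frac{\pi^2}3p^2+2p\,\mathsf C(x)\right](1+x)x^{-5/2}\,\D x=48\pi-\frac{8\pi^3}3 .
\end{equation}
\end{prop}

We first turn the integral over real twists in \eqref{eq:C} into one over imaginary twists, where the surface is symmetric and can be uniformized explicitly.
Fix $a,x>0$.
For $w>0$ put
\[
  \rho(z)=-a\log z+(1+a)\log(1+z)+x\log(w-z).
\]
The critical points of $\rho$ solve $(1+x)z^2-(w+a-x)z+aw=0$.
The discriminant is $(w-w_+)(w-w_-)$, where
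\[
  w_\pm=a+x+2ax\pm2\sqrt{ax(1+a)(1+x)}\ \ge\ 0 .
\]
There are two critical points with $0<z_1<z_2<w$ exactly when $w>w_+$.
For such $w$, let
\[
  y=\rho(z_2)-\rho(z_1),\qquad \cR=\frac{(1+z_2)(w-z_2)}{(1+x)z_2(z_2-z_1)} .
\]
Since $z_1$ and $z_2$ are critical points,
\begin{equation}\label{eq:dy}
  \frac{\D y}{\D w}=\frac{x(z_2-z_1)}{(w-z_1)(w-z_2)}=\frac{\sqrt{(w-w_+)(w-w_-)}}{w(1+w)} .
\end{equation}
Thus $y$ increases from $0$ to $\infty$, and we may regard $w$ and $\cR$ as functions of $y$.

\begin{lemma}\label{lem:cross}
We have $\cR\ge p$ and $\mathsf C(x)=\E_a\left[\int_0^\infty y\,(\cR-p)\,\D y\right]$.
\end{lemma}
\begin{proof}
The equation $\rho'(z_2)=0$ reads $\frac{x}{w-z_2}=\frac{z_2-a}{z_2(1+z_2)}$.
Hence $\cR/p=\frac{(1+z_2)^2}{(z_2-a)(z_2-z_1)}\ge1$.

Cut $S(\bG^a_{x,\theta})$ along the loop of length $1$.
The inner part is a flat disk whose boundary is straight except for a corner of angle $3\pi$ at the root.
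The outer part is of the same kind, with its corner at the pinch point.
Neither part depends on $\theta$, and both boundary parameterizations are quasisymmetric.
For $0<|\lambda|\le1$, glue the two parts to the two sides of the annulus $\{|\lambda|\le|\zeta|\le1\}$, with their corners at $\zeta=\lambda$ and $\zeta=1$.
Let $q(\lambda)=\phi_\infty'(\infty)/\phi_0'(0)$, where the unbounded flat face is now rooted at the pinch point.
By the measurable Riemann mapping theorem with parameters, $f(\lambda)=\log(\lambda q(\lambda))$ is holomorphic in $\DD$ and continuous on $\overline\DD$.

For $\lambda=e^{-\i\theta}$ we recover $S(\bG^a_{x,\theta})$.
Moving the root of the unbounded face to the pinch point re-roots it by $(1-p)\theta$.
So \eqref{eq:reroot} shows that $m(\bG^a_{x,\theta})-\i p\theta-f(e^{-\i\theta})$ does not depend on $\theta$.
Write $f=\sum_{n\ge0}f_n\lambda^n$.
Since $\frac1{2\pi}\int_0^{2\pi}\i(\theta-\pi)e^{-\i n\theta}\D\theta=-1/n$ for $n\ge1$, the expression inside $\E_a$ in \eqref{eq:C} equals
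\begin{equation}\label{eq:rotate}
  -\sum_{n\ge1}\frac{f_n}n=-\int_0^\infty\big(f(e^{-y})-f(0)\big)\,\D y=\int_0^\infty y\,\frac{\D}{\D y}f(e^{-y})\,\D y .
\end{equation}

For $\lambda=e^{-y}$ the surface has a reflection symmetry.
Its flat structure is given by an abelian differential with two simple zeros, at the two corners, and four simple poles.
The residues are $-a$ in the face containing $0$, $1+a$ in the face between the first two loops, $x$ in the third loop, and $-(1+x)$ in the unbounded face.
All six points lie on the axis of symmetry.
Placing the poles at $0,-1,w,\infty$, we see that the differential is $\D\rho$, with $0<z_1<z_2<w$, and that the inserted cylinder has height $\rho(z_2)-\rho(z_1)=y$.
The disk coordinates at $0$ and $\infty$ are, up to rotation, $\exp((\rho(z_1)-\rho)/a)$ and $\exp((\rho-\rho(z_2))/(1+x))$.
Therefore, up to an imaginary constant,
\[
  \log q=\frac{\rho(z_1)-x\log w}a+\frac{\rho(z_2)}{1+x}.
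\]
Differentiate in $w$ and use $aw=(1+x)z_1z_2$:
\[
  \frac{\D\log q}{\D w}-\frac1{1+x}\frac{\D y}{\D w}=\frac{x}{w-z_1}\left(\frac{z_1}{aw}+\frac1{1+x}\right)=\frac{x(1+z_2)}{(1+x)z_2(w-z_1)} .
\]
Dividing by \eqref{eq:dy} gives $\frac{\D}{\D y}\log q=\frac1{1+x}+\cR$.
So $\frac{\D}{\D y}f(e^{-y})=\cR-p$, and \eqref{eq:rotate} completes the proof.
\end{proof}

The contributions of $\cR$ and $p$ diverge separately, so we regularize them.
For small $\epsilon>0$ put
\[
  I_1(\epsilon)=3\iiint x^{-3/2}(1+a)^{-5/2}w^{-\epsilon/2}\,y\,\cR\ \D y\,\D a\,\D x,
\]
and define $I_2(\epsilon)$ in the same way with $p$ in place of $\cR$.
Both are finite by the next two lemmas.
Use monotone convergence on $\{w\ge1\}$ and dominated convergence on $\{w<1\}$ to get
\begin{equation}\label{eq:reg}
  \int_0^\infty2p\,\mathsf C(x)(1+x)x^{-5/2}\,\D x=\lim_{\epsilon\to0}\big(I_1(\epsilon)-I_2(\epsilon)\big).
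\end{equation}

\begin{lemma}\label{lem:I2}
Let $\mathsf g=g(a)+g(x)$.
As $\epsilon\to0$,
\[
  I_2(\epsilon)=\frac{8\pi}{\epsilon^2}-\frac{4\pi}\epsilon\,\E_a\E_x[\mathsf g]+\pi\,\E_a\E_x[\mathsf g^2]+o(1).
\]
\end{lemma}
\begin{proof}
Set $y=0$ for $w\le w_+$.
Integrating by parts,
\begin{equation}\label{eq:I2}
  I_2(\epsilon)=2\pi\,\E_a\E_x\left[\frac\epsilon4\int_0^\infty w^{-\epsilon/2}y^2\,\frac{\D w}w\right].
\end{equation}
As $w\to\infty$ we have $z_1\to a$ and $z_2/w\to1/(1+x)$, so $y=\log w-\mathsf g+o(1)$.
By \eqref{eq:dy}, for $w\geq w_+$,
\[
  1-\frac{1+w_+}{1+w}\le w\frac{\D y}{\D w}\le\frac w{1+w}.
\]
Hence $y\le w$, and $0\le y-(\log w-\mathsf g)\le(1+w_+)/w$ for $w\ge w_+$.
Both $1+w_+$ and $e^{\mathsf g}$ are comparable to $(1+a)(1+x)$.
It follows that $\int w^{-\epsilon/2}|y^2-(\log w-\mathsf g)_+^2|\,\D w/w$ is bounded uniformly in $a$, $x$ and $\epsilon\le1$.
Replacing $y$ by $(\log w-\mathsf g)_+$ in \eqref{eq:I2} gives $I_2(\epsilon)=8\pi\epsilon^{-2}\E_a\E_x[e^{-\epsilon\mathsf g/2}]+O(\epsilon)$.
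Now expand the exponential.
\end{proof}

\begin{lemma}\label{lem:I1}
As $\epsilon\to0$,
\[
  I_1(\epsilon)=\frac{8\pi}{\epsilon^2}-\frac{8\pi(3-2\log2)}\epsilon+\pi\left(16+48\log2-32\log^22-\frac{5\pi^2}3\right)+o(1).
\]
\end{lemma}
\begin{proof}
The idea is that the integrand becomes rational when the critical points are used as coordinates.
Comparing residues in $\rho'(z)=(1+x)\frac{(z-z_1)(z-z_2)}{z(z+1)(z-w)}$ gives
\[
  \frac a{1+x}=\frac{z_1z_2}w,\qquad\frac{1+a}{1+x}=\frac{(1+z_1)(1+z_2)}{1+w},\qquad p=\frac{(w-z_1)(w-z_2)}{w(1+w)} .
\]
These formulas and \eqref{eq:dy} show that, on $\{0<z_1<z_2<w\}$,
\[
  x^{-3/2}(1+a)^{-5/2}\,\D y\,\D a\,\D x=\frac{w^{-1/2}(1+w)^2(z_2-z_1)^2}{\prod_{j=1,2}(w-z_j)^{3/2}(1+z_j)^{5/2}}\,\D z_1\,\D z_2\,\D w .
\]
Substitute $w=v^2$ and $z=(v^2-t^2)/(1+t^2)$, so that $z_1,z_2$ correspond to $t_1,t_2$ with $0<t_2<t_1<v$.
The measure above becomes $8(t_1^2-t_2^2)^2(1+v^2)^{-2}t_1^{-2}t_2^{-2}\,\D t_1\,\D t_2\,\D v$.
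Writing $y=\int_{z_1}^{z_2}\rho'\,\D z$, we also get
\[
  (1+x)\cR=\frac{(1+v^2)(1+t_1^2)t_2^2}{(v^2-t_2^2)(t_1^2-t_2^2)},\qquad
  \frac y{1+x}=\int_{t_2}^{t_1}\frac{2(1+v^2)(t_1^2-t^2)(t^2-t_2^2)}{(1+t_1^2)(1+t_2^2)(v^2-t^2)\,t(1+t^2)}\,\D t .
\]
Therefore
\[
  I_1(\epsilon)=48\int_{0<t_2<t<t_1<v}\frac{v^{-\epsilon}(t_1^2-t_2^2)(t_1^2-t^2)(t^2-t_2^2)}{t_1^2(v^2-t_2^2)(v^2-t^2)\,t(1+t^2)(1+t_2^2)}\ \D t_2\,\D t\,\D t_1\,\D v .
\]
The integral over $t_1$ is
\[
  \int_t^v\frac{(t_1^2-t_2^2)(t_1^2-t^2)}{t_1^2}\,\D t_1=\frac{(v-t)^2(v^2+2tv-3t_2^2)}{3v}.
\]
Put $t_2=rt$ and $v=ut$.
The integral over $t$ is
\[
  \int_0^\infty\frac{(1-r^2)t^{2-\epsilon}}{(1+t^2)(1+r^2t^2)}\,\D t=\frac{\pi(r^{\epsilon-1}-1)}{2\cos(\pi\epsilon/2)} .
\]
We arrive at
\[
  I_1(\epsilon)=\frac{8\pi}{\cos(\pi\epsilon/2)}\int_0^1(r^{\epsilon-1}-1)\int_1^\infty u^{-\epsilon}k(u,r)\,\D u\,\D r,
  \qquad k(u,r)=\frac{(u-1)(u^2+2u-3r^2)}{u(u+1)(u^2-r^2)} .
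\]
Since $k(u,0)=\frac1u-\frac2{u^2(u+1)}$,
\[
  \int_1^\infty u^{-\epsilon}k(u,0)\,\D u=\frac1\epsilon-2(1-\log2)+2\epsilon\left(1-\frac{\pi^2}{12}\right)+O(\epsilon^2).
\]
The difference $k(u,r)-k(u,0)$ is $O(r^2u^{-3})$, and partial fractions give
\[
  \int_1^\infty\big(k(u,r)-k(u,0)\big)\,\D u=2+\frac{8r^2\log2}{1-r^2}+\frac{(1-r)^2}{r(1+r)}\log(1-r)-\frac{(1+r)^2}{r(1-r)}\log(1+r).
\]
Multiply this by $(1-r)/r$ and integrate over $(0,1)$, using
\[
  \int_0^1\frac{\log(1-r)}r\,\D r=-\frac{\pi^2}6,\qquad\int_0^1\frac{\log(1+r)}r\,\D r=\frac{\pi^2}{12},\qquad\int_0^1\frac{\log(1-r)}{1+r}\,\D r=\frac{\log^22}2-\frac{\pi^2}{12}.
\]
The result is $J=8\log2-4\log^22-\frac{\pi^2}6-2$.
Hence
\[
  I_1(\epsilon)=8\pi\left(1+\frac{\pi^2\epsilon^2}8\right)\left[\left(\frac1\epsilon-1\right)\left(\frac1\epsilon-2(1-\log2)+2\epsilon\Big(1-\frac{\pi^2}{12}\Big)\right)+J\right]+o(1),
\]
which expands to the stated formula.
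\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
The flat structure of $S(\bG_x)$ is given by $\log z+x\log(1-z)$.
This function has one critical point, $z=1/(1+x)$, with critical value $-g(x)$.
As in the proof of Lemma \ref{lem:cross}, $\re m(\bG_x)=g(x)-g(x)/(1+x)=p\,g(x)$.
The imaginary part vanishes because the root is on the axis of symmetry.

Differentiating the beta integral in its parameters, after analytic continuation where needed, gives
\begin{gather*}
  \E_x[g(x)]=2,\qquad\E_a[g(a)]=4-4\log2,\qquad\E_a[g(a)^2]=16\log2+\frac{2\pi^2}3-32\log^22,\\
  \int_0^\infty x^{-3/2}g(x)\log(1+x)\,\D x=16\pi\log2-4\pi,\qquad
  \int_0^\infty(1+x)x^{-5/2}\log^2(1+x)\,\D x=\frac{8\pi}3(1+2\log2).
\end{gather*}
For the third of these, integrate by parts and put $u=1/(1+a)$ to obtain
\[
  2\int_0^1\left[u^{-1/2}\log u\,\log(1-u)+(u^{-3/2}-u^{-1/2})\log^2(1-u)\right]\D u .
\]
The first term in \eqref{eq:integral} therefore contributes $\pi\E_x[g(x)^2]+48\pi(1-\log2)$.
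The second contributes $-\pi^3/3$.
For the third, note that
\[
  \E_a\E_x[\mathsf g]=6-4\log2,\qquad \E_a\E_x[\mathsf g^2]=\E_x[g(x)^2]+16+\frac{2\pi^2}3-32\log^22 .
\]
So the poles in Lemmas \ref{lem:I2} and \ref{lem:I1} cancel, and \eqref{eq:reg} equals $48\pi\log2-\frac{7\pi^3}3-\pi\E_x[g(x)^2]$.
The three contributions add up to $48\pi-8\pi^3/3$.
\end{proof}

\section{A martingale for the geodesic}\label{sec:mart}
We now return to the quantum cone.
The aim of this section is to prove the following.

\begin{prop}\label{prop:mart}
There is a stationary ergodic sequence $(d_n,R_n)_{n\in\ZZ}$ of square integrable complex random variables such that $d_n$ is $\cF_{e^{n+1}}$-measurable, $\E[d_n\mid\cF_{e^n}]=0$, and
\[
  \log P(e^{n+1})-\log P(e^n)-6=d_n+R_n-R_{n+1}.
\]
The real and imaginary parts of $d_0$ are uncorrelated, and $\E[d_0^2]=72-4\pi^2$.
\end{prop}

Let $K_t$ be the interior of the filled metric ball of radius $t$ around $0$, and let $V_t=U_t\setminus\overline{K_t}$.
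This is the decomposition of $U_t$ in Proposition \ref{prop:input}\ref{in:touch}, and the touching point is $P(t)$.
Define $\Lambda(U_t)$, $\Lambda(K_t)$ and $\Lambda(O_t)$ by \eqref{eq:Lambda}, with root $P(t)$ and with the branch $\log P(t)$ at the root.

Differences of these quantities do not change under $z\mapsto\lambda z$.
Since conformal structures are locally determined, $\Lambda(U_t)-\Lambda(U_1)$ is a predictable process for $t\ge1$.
For the same reason, $\Lambda(O_{t'})-\Lambda(O_t)$ and $Z_{t'}$ are functions of the rooted surface $O_t$ and of $t'-t$ when $t'\ge t$.

\begin{lemma}\label{lem:L2}
Let $T\ge1$ be a random variable such that $\log T$ has finite moments of all orders.
Then the supremum over $t\in[1,T]$ of the distances from $\log P(1)$ to $\log P(t)$, $\Lambda(U_t)$, $\Lambda(K_t)$ and $\Lambda(O_t)$ is in $L^2$.
Also, $\sup_{t\in[1,e]}|\log Z_t|\in L^2$.
\end{lemma}
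\begin{proof}
The boundary of each of the three sets meets $P$ only at $P(t)$, and it lies in $\{1\le D(0,\cdot)\le\rho\}$, where $\rho$ is the diameter of $U_{2T}$.
By Proposition \ref{prop:input}\ref{in:scale}, scaling, and a union bound over dyadic values of $T$, all moments of $\log\rho$ are finite.
Every cap satisfies $|\chi|\le4\pi$ on $[0,2\pi]$.
The first claim now follows from \eqref{eq:Lambda} and Lemma \ref{lem:osc}.
For the second, apply Doob's maximal inequality to the supermartingale $1/Z$ and the submartingale $Z^{1/4}$, both of which are integrable.
\end{proof}

\begin{lemma}\label{lem:drift}
Let $N_t=\Lambda(O_t)-3\log Z_t$.
If $T>1$ is deterministic and $S$ is a stopping time with values in $[1,T]$, then $\E[N_T-N_S\mid\cF_S]=0$.
\end{lemma}
\begin{proof}
The idea is that any drift would contradict the growth rate of $|P(t)|$.
Fix $r>0$, and let $S_0=1$ and $S_{k+1}=S_k+r\sqrt{Z_{S_k}}$.
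By Proposition \ref{prop:input}\ref{in:markov}, the increments $N_{S_{k+1}}-N_{S_k}$ form a stationary sequence, and $\log Z_{S_k}$ is a random walk.
The steps of this walk are integrable by Proposition \ref{prop:input}\ref{in:scale}, so the increments of $N$ are integrable by Lemma \ref{lem:L2}.
Let $\mathsf f(r)$ be their mean.
It is real by reflection symmetry.
We have $S_k\to\infty$ and $\log S_k=O(k)$ almost surely.

By Lemma \ref{lem:L2}, scaling and Borel--Cantelli, $N_t=\log P(t)-6\log t+o(\log t)$ almost surely as $t\to\infty$.
By \eqref{eq:holder}, $\re N_t=o(\log t)$.
So $\re N_{S_k}/k\to0$, and the ergodic theorem gives $\mathsf f(r)=0$.
Finally, Proposition \ref{prop:input}\ref{in:markov} gives $\E[N_T-N_S\mid\cF_S]=\mathsf f((T-S)/\sqrt{Z_S})$.
\end{proof}

Put $\Phi_t=\Lambda(O_t)-\Lambda(U_t)$, and for each fixed $t>0$ define
\begin{equation}\label{eq:M}
  M_t=\Lambda(U_t)-3\log Z_t+\E[\Phi_t\mid\cF_t].
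\end{equation}
For $t\ge1$ we have $M_t-\Lambda(U_1)=\E[N_t-\Lambda(U_1)\mid\cF_t]$.
By Lemmas \ref{lem:L2} and \ref{lem:drift}, this is a square integrable martingale.
We take its c\`adl\`ag version.
By optional stopping and Lemma \ref{lem:drift}, the formula \eqref{eq:M} also holds at bounded stopping times.
By Proposition \ref{prop:input}\ref{in:poisson}, the martingale lives in a continuous time change of a Poisson filtration.
It is therefore purely discontinuous and jumps only when a bubble appears.
In particular,
\begin{equation}\label{eq:bracket}
  \E[(M_e-M_1)^2]=\E\sum_{1<t\le e}(M_t-M_{t-})^2 .
\end{equation}

To describe the jumps, let
\[
  \QQ=\FF^\bullet(\D U)\ (1+x)x^{-5/2}\D x\ \frac{\D\theta}{2\pi}\ \FF(\D B)\ \OO(\D O).
\]
Proposition \ref{prop:input}\ref{in:markov}--\ref{in:disk}, scaling and the compensation formula show that for every nonnegative function $F$ of the rescaled surfaces,
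\begin{equation}\label{eq:campbell}
  \E\sum_{1<t\le e}F(U_t,x_t,\theta_t,B_t,O_t)=\frac3{2\pi}\int F\,\D\QQ .
\end{equation}
We write $\E_\QQ[\,\cdot\mid x]$ for expectation given $x$, and $(a,K,V)$ for the decomposition of $U$.

We will use four configurations.
At time $1$, under the weighted law in Proposition \ref{prop:input}\ref{in:disk}, we have those with faces $(U,O)$ and $(K,V,O)$.
At a jump time, under \eqref{eq:campbell}, we have those with faces $(U,B,O)$ and $(K,V,B,O)$.
The marked points of $V$ and $B$ are sampled from their area measures.
Every edge borders one of the Brownian disks $U$, $V$, $B$, so all four configurations are regular by Lemma \ref{lem:regular}.

Their multipliers are integrable, by Lemma \ref{lem:L2} and the Cauchy--Schwarz inequality, when we restrict to $x>\epsilon$.
Here we use that $Z_1^{-1/2}$ and the number of jumps in $[1,e]$ with $x_t>\epsilon$ are in $L^2$.
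So we can apply Proposition \ref{prop:twist} under a probability measure obtained by reweighting the law of $x$.
Let $\Xi(U)$ and $\Xi(U,x,\theta,B)$ be the integrals over $O$ of the multipliers of $(U,O)$ and $(U,B,O)$, with the roots at $P(t)$.
Define
\[
  \Delta=\Xi(U,x,\theta,B)-\Xi(U)-\i p(\theta-\pi).
\]

\begin{lemma}\label{lem:jump}
Almost surely, at every jump time $t>1$,
\[
  M_t-M_{t-}=\Delta-3\log(1+x)+\i p(\theta-\pi),
\]
where the right side is evaluated at $(U_t,x_t,\theta_t,B_t)$.
For almost every $x$,
\begin{equation}\label{eq:three}
  \E_\QQ[\Delta\mid x]=p\,g(x),\qquad\E_\QQ[\Delta^2\mid x]=(p\,g(x))^2,\qquad\E_\QQ[\i(\theta-\pi)\Delta\mid x]=\mathsf C(x).
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: the jump.}
For fixed $t$, Proposition \ref{prop:input}\ref{in:markov} gives $\E[\Phi_t\mid\cF_t]=\Xi(U_t)$.
Hence
\[
  M_{t-}=\Lambda(U_t)-3\log Z_{t-}+\Xi(U_t)
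\]
for almost every $t$.
After subtracting $\Lambda(U_1)$, both sides are predictable.
The compensator of the jumps is absolutely continuous in time, so the identity holds at all jump times.
The jump times can be enumerated by stopping times, and at such a time $\E[\Phi_t\mid\cF_t]=\Xi(U_t,x_t,\theta_t,B_t)$.
The first assertion follows from \eqref{eq:M}.
By \eqref{eq:campbell} and the square integrability of $M$, we also get $\E_\QQ[|\Delta|^2\mid x]<\infty$.

\textit{Step 2: three faces.}
In the configuration $(U,B,O)$, move the common root of $U$ and $O$ to the point of $\partial U$ opposite to the pinch point, without crossing the pinch point.
This re-roots $U$ by $\theta-\pi$ and $O$ by $(1-p)(\theta-\pi)$.
By \eqref{eq:reroot}, it changes the multiplier by $-\i p(\theta-\pi)$.
The graph is now $\bG_x$, and the joint law of the three caps is invariant under re-rooting each of them.
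In the configuration $(U,O)$, the graph is a circle, with flat multiplier $0$.
Moving the common root to an independent uniform point does not change the multiplier, and it makes the law invariant under re-rooting each cap.

Apply Proposition \ref{prop:twist} to both configurations and integrate over $O$.
The term $c$ is the same in both, and it cancels.
We find that for almost every $(U,x,B)$, the quantity $\Delta$, as a function of $\theta$ and of the position of the root of $B$, lies in the Hardy space of the bidisk and has mean $m(\bG_x)$.
It is square integrable, so the mean of $\Delta^2$ is $m(\bG_x)^2$.
By Proposition \ref{prop:flat}, this proves the first two identities in \eqref{eq:three}.

\textit{Step 3: four faces.}
For the last identity we must keep $\theta$ fixed, so we may no longer twist $U$.
We twist $K$ and $V$ instead.
Replacing $U$ by $K$ as the face containing $0$ adds $\Lambda(U)-\Lambda(K)$ to the multiplier.
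This is a function of $U$, and it is the same with or without the bubble.
So $\Xi(U,x,\theta,B)-\Xi(U)$ is also the difference of the $\OO$-averages of the multipliers of $(K,V,B,O)$ and $(K,V,O)$.

These configurations have graphs $\bG^a_{x,\theta}$ and $\bG^a$.
Given $(a,x,\theta)$, their caps are independent and invariant under re-rooting, by Proposition \ref{prop:input}.
Apply Proposition \ref{prop:twist} to both.
Again $c$ cancels, and
\[
  \E_\QQ[\Delta\mid a,x,\theta]=m(\bG^a_{x,\theta})-m(\bG^a)-\i p(\theta-\pi).
\]
Comparing with \eqref{eq:C} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mart}]
Let $d_n=M_{e^{n+1}}-M_{e^n}$ and $R_n=M_{e^n}-\log P(e^n)+6n$.
These are obtained from $(d_0,R_0)$ by rescaling the Brownian plane, so the sequence is stationary and ergodic.
It is square integrable by Lemma \ref{lem:L2}, and we have seen that the $d_n$ are martingale differences.
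Reflection conjugates $d_0$, so its real and imaginary parts are uncorrelated.

The variable $\theta-\pi$ has mean $0$ and variance $\pi^2/3$.
By Lemma \ref{lem:jump}, the mean square of a jump given $x$ is
\[
  \big(p\,g(x)-3\log(1+x)\big)^2-\frac{\pi^2}3p^2+2p\,\mathsf C(x).
\]
Combining \eqref{eq:bracket}, \eqref{eq:campbell} and Proposition \ref{prop:flat},
\[
  \E[d_0^2]=\frac3{2\pi}\left(48\pi-\frac{8\pi^3}3\right)=72-4\pi^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
It remains to combine Proposition \ref{prop:mart} with the radial estimate.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sigma_1^2$ and $\sigma_2^2$ be the variances of $\re d_0$ and $\im d_0$.
Apply the invariance principle for stationary ergodic martingale differences \cite[Theorem 18.3]{Bil99}.
The partial sums of $(d_n)_{n\geq0}$, rescaled diffusively, converge to $\sigma_1W^1+\i\sigma_2W^2$.
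By stationarity and the reversibility of Brownian motion, the same holds for the sums over negative indices.

The variables $R_k$ are identically distributed and square integrable.
So are the oscillations of $\log P$ over the intervals $[e^k,e^{k+1}]$, by Lemma \ref{lem:L2}.
Their maxima over $|k|\le Cn$ are therefore $o(\sqrt n)$ in probability.
This proves the theorem with $\sigma_1$ and $\sigma_2$ as the coefficients.

Lemma \ref{lem:radial} identifies $\sigma_1^2=36$.
Proposition \ref{prop:mart} gives $\sigma_1^2-\sigma_2^2=\E[d_0^2]=72-4\pi^2$.
Hence $\sigma_2^2=4\pi^2-36$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By \eqref{eq:holder}, the ray $P$ first hits $\{|z|=\epsilon\}$ at time $\epsilon^{1/6+o(1)}$.
Theorem \ref{thm:main} therefore gives the result for an initial segment of $P$, with variance $(4\pi^2-36)/6=\frac23(\pi^2-9)$.

On $\DD$, the quantum cone has the law of a whole-plane GFF minus $\gamma\log|\cdot|$.
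By confluence \cite{GM20,GPS22} and locality, all geodesics from $0$ have the same germ at $0$.
For every $\delta>0$, this germ is determined by $\mathcal G_\delta=\sigma(h|_{\delta\DD})$.
So $\Theta_\epsilon$ differs from a $\mathcal G_\delta$-measurable variable by an amount which stays bounded as $\epsilon\to0$.
The $\sigma$-algebra $\bigcap_\delta\mathcal G_\delta$ is trivial.
If $Y$ is a probability density, it follows that $\E[Y\mid\mathcal G_\delta]\to1$ in $L^1$ as $\delta\to0$.
Hence the limit law is unchanged when we weight by $Y$, which proves the result for $h'$.

Finally, let $\phi$ be any conformal map fixing $0$, possibly depending on $h'$.
By \cite{Dev26}, $\phi\circ P'$ is a geodesic of the field in the new chart.
Since $\log(\phi(z)/z)$ is bounded near $0$, the change of chart alters arguments and logarithms of radii by bounded amounts.
This does not affect the limit.
\end{proof}

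\end{document}
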